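# INTERSECTIONS OF ORBITS IN POSITIVE CHARACTERISTIC

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two rational maps over a field of characteristic $p$ which have orbits with infinite intersection either share an iterate or are both dynamically affine. For polynomials, the exceptional pairs are additive up to translation, and their additive parts are endomorphisms of one Drinfeld module. The additive case rests on a normal form given by a fixed point theorem. We also extend Ritt's classification of commuting rational maps to characteristic $p$.

## 1. Introduction

Two maps with a common iterate have many orbits with infinite intersection. Ghioca, Tucker and Zieve [GTZ1, GTZ2] proved the converse for complex polynomials of degree at least $2$, and Pakovich [P3] proved it for complex rational maps satisfying a tameness condition.

In characteristic $p$ the converse is false. Over $\mathbb F_2(t)$, the polynomials $f=x^2+x$ and $g=x^2+t^2+t$ share no iterate, but $f^n(t)=g^n(0)$ whenever $n$ is a power of $2$. Coccia, Ghioca, Lee and Nam [CGLN] studied this phenomenon and obtained partial results. They conjectured that all polynomial counterexamples come from additive polynomials tied by a commutation relation.

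Our Main Theorem proves this dichotomy and identifies the relation: the two additive polynomials commute with a third one. An example shows that they need not have commuting iterates. The theorem also covers rational maps, with no assumption on degrees, ramification or separability. To our knowledge it is new even for polynomials, and so is the classification of commuting maps in Section 5.

The proof has a geometric part and a valuation-theoretic part. The first studies the genus of the curves $f^m(x)=g^n(y)$. It develops Pakovich's observation [P1] that a fibre product of small genus and large degree forces a Galois closure of small genus.

For additive polynomials the genus gives no information. There we use a normal form, whose construction resembles the way Peran, Resman, Rolin and Servi [PRRS] normalize hyperbolic transseries. They write the conjugacy equation as $\mathcal T(h)=\mathcal S(h)$, with $\mathcal T$ a homothety and $\mathcal S$ a stronger contraction, and control the solution by working in an invariant subspace. We state our construction, for twisted Laurent series, in these terms. The formal normal form is classical for Drinfeld modules (see [Y]). What we need is a bound on the normalizing series, which then controls the zeros of all the differences of iterates at once.

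## 2. The main result and its setting

### 2.1. Notation

Let $k$ be an algebraically closed field of characteristic $p$, and let $\mathbb F=\overline{\mathbb F}_p$. Rational maps have degree at least $2$, and $f^n$ is the $n$-th iterate of $f$. We write $\mathrm{Fr}_q(x)=x^q$. Additive polynomials form the ring $k\{\tau\}$, where $\tau=\mathrm{Fr}_p$ and $\tau c=c^p\tau$.

Let $\mathbb G$ be $\mathbb G_a$, $\mathbb G_m$ or an elliptic curve. An *affine map* of $\mathbb G$ is an endomorphism followed by a translation. Let $\Gamma$ be a finite group of affine automorphisms, with quotient map $\pi:\mathbb G\to\mathbb G/\Gamma\subseteq\mathbb P^1$. A rational map $f$ is *dynamically affine, covered by $\pi$*, if $f\circ\pi=\pi\circ\psi$ for an affine map $\psi$.

### 2.2. The main result

**Main Theorem.** *Let $f,g\in k(x)$ and $\alpha,\beta\in\mathbb P^1(k)$. Suppose that $\{f^m(\alpha)\}_m\cap\{g^n(\beta)\}_n$ is infinite, and that $f$ and $g$ have no common iterate. Then:*

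1. *Both $f$ and $g$ are dynamically affine.*
2. *If $f$ and $g$ are polynomials, then in a suitable affine coordinate*
$$f(x)=A(x),\qquad g(x)=B(x-c)+c,$$
*with $c\in k$ and $A,B\in k\{\tau\}$. Moreover, some $P\in k\{\tau\}\setminus k$ commutes with both $A$ and $B$.*

**Remark 2.1.** The last assertion says that $A$ and $B$ are endomorphisms of the Drinfeld module defined by $P$. Part 2 also shows that the quotients of additive polynomials by groups of roots of unity give no further exceptions.

**Example 2.2.** Let $p=2$, $\omega\in\mathbb F_4\setminus\mathbb F_2$ and $t\in k\setminus\mathbb F$. Put
$$A=\tau^3+\omega\tau+\omega,\qquad B=\tau^3+\omega^2\tau+\omega,\qquad f=A,\qquad g(x)=B(x+t^2)+t^2 .$$
Then $f^n(t)=g^n(t+t^2)$ whenever $n$ is a power of $2$. However, no additive conjugates of $f$ and $g$ have commuting iterates. We check this in Subsection 4.4.

## 3. Preliminaries to the proof of the Main Theorem

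### 3.1. A fixed point theorem and some classical results

The following is a variant of [PRRS, Proposition 3.2].

**Proposition 3.1.** *Let $\mathcal X$ be a complete metric space and $\mathcal X_1\subseteq\mathcal X$. Let $\mathcal T:\mathcal X_1\to\mathcal X$ be a bijective isometry and $\mathcal S:\mathcal X\to\mathcal X$ a contraction. Then $\mathcal T(h)=\mathcal S(h)$ has a unique solution in $\mathcal X_1$.*

*Proof.* Apply Banach's theorem to $\mathcal S\circ\mathcal T^{-1}$. ∎

We use the following published results.

- **Castelnuovo–Severi** [St, Theorem 3.11.3]. If a function field $M=M_1M_2$ has degree $n_i$ over $M_i$, and $M_i$ has genus $g_i$, then $M$ has genus at most $n_1g_1+n_2g_2+(n_1-1)(n_2-1)$.
- **Dickson** (see [F]). A finite subgroup of $\mathrm{PGL}_2(k)$ of order $>60$ is cyclic or dihedral with rotation group of order prime to $p$, or is $V\rtimes\mu_m$ with $0\ne V\subset\mathbb G_a$, or is $\mathrm{PSL}_2(q)$ or $\mathrm{PGL}_2(q)$. An abelian subgroup of order $>4$ lies in a conjugate of $\mathbb G_m$ or $\mathbb G_a$.
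- **Lang.** If $\mu$ is a Möbius map and $q=p^r>1$, then $\mu\circ\mathrm{Fr}_q$ is conjugate to $\mathrm{Fr}_q$.
- **Samuel** [Sa]. Let a smooth projective curve of genus $\ge2$ have infinitely many points over a finitely generated field of characteristic $p$. Over a finite extension of that field, it is isomorphic to a curve defined over a finite field, and its points form finitely many Frobenius orbits.
- **de Franchis.** There are finitely many maps of given positive degree between two curves of genus $\ge2$.
- **Siegel–Mahler.** For integers $d,e\ge2$ and $\gamma_1,\gamma_2,\gamma_3\in\mathbb Q^\times$, the equation $\gamma_1d^m-\gamma_2e^n=\gamma_3$ has finitely many solutions.
- **Small–Warfield** [SW]. A finitely generated algebra over a field which is a domain of Gelfand–Kirillov dimension one is a finite module over its centre.

### 3.2. Normal forms of additive polynomials

Let $\mathbb K$ be a complete algebraically closed valued field of characteristic $p$. Give the skew field $\mathbb K((\tau^{-1}))$ the $\tau^{-1}$-adic metric. For $P=\sum c_i\tau^i$ and $\rho\ge1$, put $|P|_\rho=\sup|c_i|\rho^{p^i}$. Then
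$$|P'|_\rho\le\rho'\quad\Longrightarrow\quad|PP'|_\rho\le|P|_{\rho'}.\tag{3.1}$$

**Proposition 3.2.** *Let $A\in\mathbb K\{\tau\}$ be monic of degree $r\ge1$ in $\tau$. Choose $R\ge1$ with $|A|_R=R^{p^r}$. There is $U\in1+\tau^{-1}\mathbb K[[\tau^{-1}]]$ such that*
$$U^{-1}AU=\tau^r,\qquad|U|_R=|U^{-1}|_R=R.$$
*Moreover, if $P\in\mathbb K\{\tau\}$ is nonzero and $U^{-1}PU\in\mathbb F((\tau^{-1}))$, then the leading coefficient of $P$ lies in $\mathbb F$, and $P$ has no zero $z$ with $|z|>R$.*

*Proof.* Put $q=p^r$, and let $\mathcal X$ be the complete space of $h\in\tau^{-1}\mathbb K[[\tau^{-1}]]$ with $|h|_R\le R$. For $U=1+h$, the conjugacy equation reads $\mathcal T(h)=\mathcal S(h)$, where
$$\mathcal T(h)=\tau^{-r}h\tau^r-h,\qquad\mathcal S(h)=(\tau^{-r}A-1)(1+h).$$
By (3.1), $\mathcal S$ preserves $\mathcal X$, and it is a contraction.

The operator $\mathcal T$ acts on each coefficient by $u\mapsto u^{1/q}-u$. This additive map is surjective, has kernel $\mathbb F_q$, and preserves $\max(1,|u|)$. Let $\mathcal X_1\subset\mathcal X$ consist of the series with coefficients in a fixed additive complement of $\mathbb F_q$. Then Proposition 3.1 gives $U$. The bound on $U^{-1}=\sum(-h)^n$ follows from (3.1).

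Finally, let $P=UP_0U^{-1}$, where $P_0\in\mathbb F((\tau^{-1}))$ has degree $e\ge0$. Then $P$ and $P_0$ have the same leading coefficient, and (3.1) gives $|P|_R\le R^{p^e}$. So the leading term of $P(z)$ strictly dominates for $|z|>R$. ∎

### 3.3. Orbits of additive polynomials

In the situation of the Main Theorem, all the data lie in a finitely generated field $K$, which we enlarge when needed. We may assume $k=\overline K$. Choose strictly increasing sequences $m_i,n_i$ such that the points
$$w_i=f^{m_i}(\alpha)=g^{n_i}(\beta)$$
are distinct. In particular,
$$f^a(w_i)=g^b(w_i)=w_{i'}\qquad(i'>i,\ a=m_{i'}-m_i,\ b=n_{i'}-n_i).\tag{3.2}$$

**Lemma 3.3.** *Let $f,g$ be polynomials of degrees $d,e$. There is a discrete valuation $v$ on $K$ with $v(w_i)\to-\infty$. The ratio $d^{m_i}/e^{n_i}$ is eventually constant.*

*Proof.* Choose a normal projective model of $K$. The orbit of $\alpha$ has poles along only finitely many prime divisors. If their orders were bounded, the orbit would lie in a finite-dimensional $\mathbb F_p$-space. So it is unbounded at some $v$. For large $m$ we then have
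$$-v(f^m(\alpha))=\gamma d^m+\gamma',\qquad\gamma\in\mathbb Q_{>0},\ \gamma'\in\mathbb Q,\tag{3.3}$$
and likewise for $g$. Apply Siegel–Mahler. ∎

**Proposition 3.4.** *Suppose that $f=A$ and $g(x)=B(x-c)+c$, with $A,B$ additive, have orbits with infinite intersection. Then some $P\in k\{\tau\}\setminus k$ commutes with $A$ and $B$. If $c=0$, then $A$ and $B$ have a common iterate.*

*Proof.* Let $\mathbb K\supseteq k$ be complete and algebraically closed for the valuation of Lemma 3.3. That lemma gives iterates $A_1,B_1$ of $A,B$, of the same degree $q=p^r$, and orbits $\xi_n=A_1^n(\xi)$ and $\eta_n=B_1^n(\eta)$, such that $\xi_n=\eta_n+c$ for all $n$ in an infinite set $I$. Both $|\xi_n|$ and $|\eta_n|$ are comparable to $\rho^{q^n}$, for some $\rho>1$.

Rescale so that $A_1$ is monic, and let $U$ normalize $A_1$ as in Proposition 3.2. Applying that proposition to a monic conjugate of $B_1$ gives $V$, of degree $0$, with $V^{-1}B_1V=\tau^r$. Write
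$$W=U^{-1}V=\sum_{j\ge0}\lambda_j\tau^{-j}.$$

*Step 1: all $\lambda_j$ lie in $\mathbb F$.* Suppose that $\lambda_j$ is the first coefficient outside $\mathbb F$, and put $\theta=p^{-j-1}$. Truncate $U^{-1}$ and $V^{-1}$ after $\tau^{-j}$, and evaluate them at $\xi_n$ and $\eta_n$ respectively. Call the results $z_n$ and $z'_n$.

The identities $U^{-1}A_1=\tau^rU^{-1}$ and $U^{-1}=WV^{-1}$ give
$$z_{n+1}=z_n^q+O(\rho^{\theta q^{n+1}}),\qquad z_n=\sum_{l\le j}\lambda_l(z_n')^{1/p^l}+O(\rho^{\theta q^n})\quad(n\in I).$$
The first estimate also holds for $z_n'$. Put $\zeta_n=z_n^{1/q^n}$ and $\zeta'_n=(z_n')^{1/q^n}$. As $n'>n\to\infty$, the differences $\zeta_{n'}-\zeta_n$ and $\zeta'_{n'}-\zeta'_n$ have absolute value at most $\rho^{\theta+o(1)}$, while $|\zeta_n'|\to\rho$.

Choose large $n<n'$ in $I$ such that $\lambda_l^{1/q^n}=\lambda_l^{1/q^{n'}}$ for all $l<j$. Extract roots in the second estimate, for $n$ and for $n'$, and subtract. This gives
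$$\big|\lambda_j^{1/q^n}-\lambda_j^{1/q^{n'}}\big|\,\rho^{p\theta}\le\rho^{\theta+o(1)}.$$
The first factor is the $q^{n'}$-th root of $\prod|\lambda_j-u|$, where $u$ runs over $\mathbb F_{q^{n'-n}}$. At most one term of this product is smaller than $1$, and that term is at least $\operatorname{dist}(\lambda_j,\mathbb F)>0$. So the first factor is at least $1-o(1)$, a contradiction.

*Step 2: conclusion.* The series $U^{-1}AU$ and $V^{-1}BV$ commute with $\tau^r$, so their coefficients lie in $\mathbb F_q$. By Step 1, the ring $\mathcal R=\mathbb F_p\langle A,B\rangle$ lies in $U\,\mathbb F((\tau^{-1}))\,U^{-1}$. Hence the last assertion of Proposition 3.2 applies to every nonzero element of $\mathcal R$.

If $c=0$, then for $n<n'$ in $I$ the element $A_1^{n'-n}-B_1^{n'-n}$ vanishes at $\xi_n$. As soon as $|\xi_n|>R$, this element is zero.

In general, the leading coefficients of elements of $\mathcal R$ lie in the finite field $K\cap\mathbb F$. So the elements of degree at most $n$ in $\tau$ form an $\mathbb F_p$-space of dimension $O(n)$. By Small–Warfield the centre of $\mathcal R$ is infinite, so it contains an element of positive degree. ∎

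### 3.4. Flat fields

Fix an algebraic closure $\mathcal K$ of $k(x)$. In this subsection and the next, all fields are perfect subfields of $\mathcal K$ strictly containing $k$.

A *curve field* is the perfect closure of a function field. It has a well-defined genus and set of places. Extensions of curve fields correspond to separable maps of curves. The other fields are called *infinite*. We put $X_0=k(x)^{\rm perf}$. The $k$-automorphisms of $X_0$ are the maps $x\mapsto\mu(x)^{p^i}$, with $\mu$ Möbius and $i\in\mathbb Z$. We call $i$ the *exponent*.

A field is *flat* if all its curve subfields have genus at most $1$.

**Lemma 3.5.**

1. *Let $M_1,M_2,C$ be curve fields containing $L$, and put $n_i=[M_i:L]$. If $M_1C$ and $M_2C$ are flat and $[C:L]>(n_1n_2)^2$, then $M_1M_2$ is flat.*
2. *Let $(M_j)$ and $(M_j')$ be increasing sequences of genus zero fields with infinite union. If both have bounded index in $M_jM_j'$, then $\bigcup M_jM_j'$ is flat.*

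*Proof.* In 1, Castelnuovo–Severi bounds the genus of $M_1M_2C$ by $n_1n_2+1$. If $M_1M_2$ had genus $\ge2$, Hurwitz's formula would bound it below by $1+[C:L]/(n_1n_2)$. In 2, the genus of $M_jM_j'$ is bounded in the same way, and Hurwitz's formula applies again. ∎

By part 1, two flat fields containing a common infinite field have a flat compositum. Hence **every infinite flat field $T$ lies in a unique maximal flat field $\Omega(T)$**. Every infinite subfield $T'$ of $\Omega(T)$ satisfies $\Omega(T')=\Omega(T)$. This construction commutes with the automorphisms of $\mathcal K$ that preserve $k$.

**Lemma 3.6.** *Let $M'/M$ be an extension of genus zero fields. If infinitely many automorphisms of $M'$ of exponent zero preserve $M$, then $M'/M$ is Galois.*

*Proof.* Let $h$ be the corresponding separable map. The pairs of Möbius maps $(\mu,\nu)$ with $h\mu=\nu h$ form an infinite algebraic group. This group contains $\mathbb G_m$ or $\mathbb G_a$, acting with a dense orbit on each line. Between these orbits, $h$ is a separable isogeny. ∎

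**Lemma 3.7.** *Let $\Omega$ be flat and Galois over a subfield, with infinite group $G$. The set $N$ of elements of $G$ with open centralizer is an open normal abelian subgroup.*

*Moreover, for a cofinal family of $G$-stable curve fields $M\subset\Omega$, the complement of the fixed points of $N$ on the curve of $M$ is $\mathbb G_a$, $\mathbb G_m$ or an elliptic curve. The group $G$ acts on it by affine maps, and $N$ is the subgroup acting by translations.*

*Proof.* Write $G=\varprojlim G_M$, where $G_M$ is the image of $G$ in $\operatorname{Aut}M$. If $\Omega$ has a subfield of genus one, all large $M$ have genus one, and the transition maps are isogenies. Let $N_M\subseteq G_M$ be the translation subgroup.

Otherwise all $M$ have genus zero. For large $M$, the group $G_M$ has a proper quotient of order $>60$, so it is neither $\mathrm{PSL}_2(q)$ nor $\mathrm{PGL}_2(q)$. On a cofinal family it is therefore always cyclic or dihedral, or always of the form $V\rtimes\mu_m$. Let $N_M$ be the rotation group or $V$, accordingly. The kernel of a transition map $G_{M'}\to G_M$ lies in $N_{M'}$, since otherwise its image would have order at most $2$, or order prime to $p$, respectively.

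In each case $N_{M'}$ is the preimage of $N_M$, so $\varprojlim N_M$ is open, normal and abelian. An element outside $N_M$ centralizes at most four elements of $N_M$. Hence this limit is $N$. ∎

### 3.5. The flat field of a rational map

Let $f$ have separable degree $\delta>1$. Extend $x\mapsto f(x)$ to a $k$-automorphism $\hat f$ of $\mathcal K$, and put
$$X_j=\hat f^{-j}X_0,\qquad T_f=\bigcup_jX_j,\qquad\Omega=\Omega_f=\Omega(T_f).$$
Then $[X_{j+1}:X_j]=\delta$ and $\hat f\Omega=\Omega$.

For $\gamma\in\operatorname{Gal}(\mathcal K/X_0)$, we have $\gamma\Omega=\Omega$ if and only if $X_j\cdot\gamma X_j$ is flat for every $j$. Such $\gamma$ form a closed subgroup, whose fixed field we call the *core* $Z$. It is the smallest extension of $X_0$ over which $\Omega$ is Galois. It lies in every infinite field between $X_0$ and $\Omega$, and in particular in $T_f$.

**Lemma 3.8.** *For each curve field $L\subseteq Z$ there is $\kappa$ such that every curve field $M$ with $X_0\subseteq M\subseteq\Omega$ and $[M:X_0]>\kappa$ contains $L$.*

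*Proof.* The closed sets $\{\gamma:X_j\cdot\gamma X_j\text{ is flat}\}$ decrease, and their intersection fixes $L$. By compactness, one of them already fixes $L$. By Lemma 3.5(1), that set contains $\operatorname{Gal}(\mathcal K/M)$ as soon as $[M:X_0]>\delta^{4j}$. ∎

**Proposition 3.9.**

1. *If $Z$ is a curve field, then $Z=X_0$. There is a map $\pi:\mathbb G\to\mathbb G/\Gamma$, depending only on $\Omega$, which covers every rational map $h$ having an extension with $\hat h\Omega=\Omega$. The field $C$ of $\mathbb G$ lies in $\Omega$. The extension $\Omega/C$ is abelian and unramified over $\mathbb G$, and $\Gamma$ contains no nontrivial translation.*
2. *If $Z$ is infinite, then $Z=T_f$.*

*Proof of 1.* We have $Z\subseteq X_j$ for some $j$. So $\Omega$ is Galois over $X_j$, and therefore over $\hat f^jX_j=X_0$. Apply Lemma 3.7 to $G=\operatorname{Gal}(\Omega/X_0)$, and put $C=\Omega^N$ and $\Gamma=G/N$. The curve of $C$ is a quotient by translations, and we take for $\mathbb G$ the locus where $\Omega/C$ is unramified.

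The group $G$ is open in $\hat hG\hat h^{-1}=\operatorname{Gal}(\Omega/\hat hX_0)$. By the definition of $N$, it follows that $N\subseteq\hat hN\hat h^{-1}$. Thus $\hat hC\subseteq C$, and by Lemma 3.7 this extension is a quotient of $\mathbb G$ by translations. So $h$ lifts to a self-map of $\mathbb G$ composed of such a quotient, a power of Frobenius and an isomorphism. This map is affine.

*Proof of 2.* A flat field is abelian over any subfield of genus one. Since $Z$ is infinite, all curve fields in $\Omega$ therefore have genus zero.

Put $G=\operatorname{Aut}(\Omega/X_0)=\operatorname{Gal}(\Omega/Z)$, and let $c$ be its index in $\hat fG\hat f^{-1}$. Then $[ZX_j:Z]=c^j$. If $c=1$ we are done. If $c=\delta$, then $Z\cap X_j=X_0$ for all $j$, which is impossible. Suppose then that $1<c<\delta$.

Take $N$ from Lemma 3.7 and put $N_j=\hat f^jN\hat f^{-j}$. These abelian groups increase, with $[N_{j+1}:N_j]=c$ and $N_j\cap G=N$. Write $\Omega^N=Z(\theta)$. Since $\Omega^N=\Omega^{N_1}X_0$, there is a curve field $L_1\subseteq\Omega^{N_1}$ such that $L_1X_0$ contains $\theta$ and is Galois over $L_1$ with group $N_1/N$. Choose a curve field $L\subseteq Z$ with $\hat f^{-1}L_1\subseteq L(\theta)$, and let $\kappa$ be given by Lemma 3.8.

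Fix a large $j$. Call a curve field $M$ *admissible* if $X_0(\theta)\subseteq M\subseteq\Omega^N$ and $N_jM=M$. Such fields exist. We claim that if $M$ is admissible and $[M:X_0]>\kappa$, then $M'=\hat fM\cdot X_0$ is admissible and
$$[M':X_0]=\frac c\delta\,[M:X_0].\tag{3.4}$$

Indeed, $\hat fM\supseteq L_1$. Hence $\theta\in M'$, and $M'/\hat fM$ is Galois with group $N_1/N$. This gives (3.4).

The large abelian group $N_j/N_1$ acts faithfully on $\hat fM$. In a suitable coordinate $z$ it acts by multiplications if $p\nmid c$, and by translations otherwise. The $N_j$-conjugates of $M'$ generate a Galois extension of $\hat fM$ of genus zero, which has at most three branch points. These form an invariant set, so they lie in $\{0,\infty\}$, respectively in $\{\infty\}$. Hence $M'$ is given by $z=(z')^c$, respectively by $z=A(z')$ with $A$ additive. The first extension is invariant under multiplications and the second under translations. So $N_jM'=M'$, and the claim follows.

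By (3.4), for every large $j$ there is an admissible field of degree at most $\kappa$. Hence the conjugates of $X_0$ under $N_\infty=\bigcup N_j$ generate a curve field $H$. The fields $\hat f^{-n}H\supseteq H$ are all $N_\infty$-stable, and $N_\infty$ acts on them through infinite torsion groups. By Lemma 3.6 they are Galois over $H$. Their union is an infinite subfield of $\Omega$, so $\operatorname{Gal}(\mathcal K/H)$ preserves $\Omega$. Thus $Z\subseteq H$, a contradiction. ∎

In the second case, the sequence of correspondences $f^{-j}\circ g^n$, which resembles the generalized Koenigs sequence of [PRRS], has bounded separable degree. This forces a relation between $f$ and $g$.

**Proposition 3.10.** *Let $f$ and $g$ have separable degree $>1$. Suppose that $\Omega_f=\Omega_g$ and that the core $Z$ is infinite. Then either $f$ and $g$ have a common iterate, or in some coordinate both are defined over a finite field $\mathbb F_q$ and $f^a=\mathrm{Fr}_q^c\circ g^b$, with $a,b\ge1$ and $c\in\mathbb Z$.*

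*Proof.* Here $Z=T_f=T_g$. Put $Y_n=\hat g^{-n}X_0$. Apply Lemma 3.8 to $X_1$ and translate by powers of $\hat f$. We find that every curve field between $X_0$ and $Z$ contains some $X_j$ with bounded index. The same holds with the $Y_n$.

Applying this twice and comparing degrees gives a constant $l$, and indices $j=j(n)$, such that $X_j\subseteq Y_n\subseteq X_{j+l}$. Put $v_n=\hat f^{j(n)}\hat g^{-n}\in\operatorname{Aut}(Z/k)$. The fields $v_nX_0$ lie between $X_0$ and $X_l$, so there are finitely many of them. Hence infinitely many $v_n$ lie in one left coset of the stabilizer $S$ of $X_0$ in $\operatorname{Aut}(Z/k)$.

An automorphism of $Z$ over $X_0$ extends to one preserving $\Omega$, so it is trivial. Thus $S$ acts faithfully on $X_0$. By Lemma 3.8, all $S$-conjugates of a given $X_j$ lie in one curve field. So a subgroup of finite index preserves $X_j$.

Let $S^0\subseteq S$ be the subgroup of exponent zero. If it were infinite, Lemma 3.6 would make every $X_j$ Galois over $X_0$, and then $Z=X_0$. So $S^0$ is finite. If $S=S^0$, two of the $v_n$ coincide, which gives a common iterate.

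Otherwise take $\sigma\in S$ of positive exponent. Then $\langle\sigma\rangle$ has finite index in $S$. After replacing $\sigma$ by a power, it preserves $X_1$ and $Y_1$. Then $\hat f\sigma\hat f^{-1}$ and $\hat g\sigma\hat g^{-1}$ lie in $S$ and have the same exponent as $\sigma$. So a further power of $\sigma$ commutes with $\hat f$ and $\hat g$. By Lang's theorem we may assume that $\sigma(x)=x^q$, and then $f,g\in\mathbb F_q(x)$. Finally, $v_{n'}=v_n\sigma^c$ for some $n'>n$ and some $c$, which gives the relation. ∎

## 4. The proof of the Main Theorem

Keep the notation of Subsection 3.3. Fix a nonprincipal ultrafilter on the indices $i$, and let $K^*\subset k^*$ be the ultrapowers of $K\subset k$. Define elements of $K^*$ by
$$x_j=\big(f^{m_i-j}(\alpha)\big)_i,\qquad y_j=\big(g^{n_i-j}(\beta)\big)_i .$$
The element $x=x_0=y_0$ is transcendental over $k$. We take for $\mathcal K$ the algebraic closure of $k(x)$ in $k^*$, and choose $\hat f$ and $\hat g$ so that $\hat f(x_{j+1})=x_j$ and $\hat g(y_{j+1})=y_j$. There are two cases:

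- Case (a): both separable degrees exceed $1$, and $T_fT_g$ is flat.
- Case (b): one of the maps is purely inseparable, or $T_fT_g$ is not flat.

### 4.1. Proof of part 1 in case (a)

Here $\Omega_f=\Omega_g$. Suppose that the core is infinite. Since there is no common iterate, Proposition 3.10 shows that $f$ and $g$ are defined over a finite field in some coordinate. In that coordinate $w_i$ is transcendental over $\mathbb F$, because its orbit is infinite. Then (3.2) gives $f^a=g^b$, a contradiction.

So the core is a curve field. By Proposition 3.9, both maps are covered by the same $\pi$.

### 4.2. Proof of part 1 in case (b)

There are $t\in K\setminus\mathbb F$ and integers $e_i$, tending to infinity along the ultrafilter, with the following property. If $\Phi$ is the automorphism $(a_i)\mapsto(a_i^{p^{e_i}})$ of $k^*$, then $x$ is algebraic over $k(s)$, where $s=\Phi(t)$.

Indeed, if one of the maps is purely inseparable, Lang's theorem conjugates it to some $\mathrm{Fr}_q$, and we can arrange $k(s)=k(x)$. Otherwise some $k(x_j,y_j)$ has genus $\ge2$. By Samuel's theorem, almost all the corresponding points lie in one infinite Frobenius orbit, and we take for $t$ a transcendental coordinate of its first point.

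Let $E$ be the algebraic closure of $\mathbb F(t)$ in $k$. The fields $k$ and $\Phi(E)$ are linearly disjoint over $\mathbb F$. Hence the perfect fields between $k(s)$ and $k\Phi(E)$ are exactly the fields $k\Phi(E')$, with $E'$ perfect and $\mathbb F(t)\subseteq E'\subseteq E$. Two groups act on $k\Phi(E)$.

- The group $\Sigma=\operatorname{Aut}(k/\mathbb F)$ acts on $k$ and fixes $\Phi(E)$. It preserves all the intermediate fields above.
- The group $\Delta=\operatorname{Aut}(k/K\mathbb F)$ acts coordinatewise on $k^*$. It fixes $K^*$ and commutes with $\Phi$. Its image in $\operatorname{Aut}(E/\mathbb F(t))$ is open.

**Lemma 4.1.** *We have $K^*\cap\mathcal K\subseteq k\Phi(E)$. If $f$ has separable degree $>1$, then $\Omega_f$ is Galois over $X_0$, and is preserved by every extension to $\mathcal K$ of an element of $\Sigma$. The same holds for $g$.*

*Proof.* Let $\xi\in K^*\cap\mathcal K$. Choose $t'\in E$ such that $\mathbb F(t,t')$ has genus $\ge2$. The curve with function field $k(s,\Phi(t'),\xi)$ has genus $\ge2$, and has infinitely many points over $K(t')$. By Samuel's theorem it is defined over $\mathbb F$. By de Franchis's theorem, so is its map to the curve of $k(s,\Phi(t'))$. Hence its function field is generated over $k$ by elements algebraic over $\mathbb F(s)$. These lie in $\Phi(E)$, which proves the first assertion.

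Let $E_\Delta$ be the fixed field of $\Delta$ in $E$, and put $L=X_0\Phi(E_\Delta)$. This is a curve field. The field $X_jL$ has the form $k\Phi(E_j)$, and it is $\Delta$-stable because $\Delta$ fixes $x_j$. So $E_j$ is Galois over $E_\Delta$, and $X_jL$ is Galois over $L$.

Let $\gamma$ either belong to $\operatorname{Gal}(\mathcal K/L)$ or extend an element of $\Sigma$. Then $\gamma$ preserves each $X_jL$, in which $X_j$ and $\gamma X_j$ have index at most $[L:X_0]$. By Lemma 3.5(2), $T_f\cdot\gamma T_f$ is flat, so $\gamma\Omega_f=\Omega_f$. In particular the core lies in $L$, and Proposition 3.9(1) applies. ∎

Each of the two maps is therefore either conjugate to some $\mathrm{Fr}_q$, or dynamically affine by Proposition 3.9. This proves part 1.

### 4.3. Proof of part 2

Let $f$ be a polynomial of separable degree $>1$, covered by the map $\pi$ of Proposition 3.9. The tower $T_f$ is totally ramified over $\infty$, whereas $\Omega_f/C$ is unramified over $\mathbb G$. So the points above $\infty$ lie outside $\mathbb G$. Up to affine changes of the coordinate $x$, this leaves three possibilities:

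1. $\mathbb G=\mathbb G_m$ and $\pi(z)=z$, and $f$ is a monomial.
2. $\mathbb G=\mathbb G_m$ and $\pi(z)=z+1/z$, and $f$ is covered by $\pm z^d$.
3. $\mathbb G=\mathbb G_a$ and $\pi(z)=z^m$ with $p\nmid m$. If $m=1$, then $f$ is conjugate to an additive polynomial. If $m\ge2$, the affine map covering $f$ fixes $0$, so it is additive.

A purely inseparable polynomial is conjugate to an additive one.

**Lemma 4.2.** *If the polynomials $f$ and $g$ are covered by the same $\pi$, then $\pi$ is of type 3 with $m=1$.*

*Proof.* For types 1 and 2, take $i$ large in (3.2). By Lemma 3.3, $f^a$ and $g^b$ have the same degree. So one is a constant multiple of the other. They take the same nonzero value at $w_i$, hence they are equal, contrary to our hypothesis.

For type 3 with $m\ge2$, let $A$ and $B$ cover $f$ and $g$, and choose $\alpha',\beta'$ above $\alpha,\beta$. Then $A^{m_i}(\alpha')=B^{n_i}(\zeta_i\beta')$ with $\zeta_i\in\mu_m$. On a subsequence $\zeta_i$ is constant. Proposition 3.4 with $c=0$ then gives a common iterate, again a contradiction. ∎

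This settles the form of $f$ and $g$ in case (a). Case (b) needs two more lemmas.

**Lemma 4.3.** *In case (b), the degrees of $f$ and $g$ are powers of $p$.*

*Proof.* Put $s_i=t^{p^{e_i}}$, and take $v$ from Lemma 3.3. Infinitely many pairs $(w_i,s_i)$, with $e_i\to\infty$, satisfy one nonzero polynomial equation over $k$.

Suppose that $v(t)=0$. Since $v(w_i)\to-\infty$, a subsequence of $(s_i)$ tends to a root of the leading coefficient of this equation. So the residue of $t$ is algebraic over $\mathbb F_p$. Subtracting an element of $\mathbb F$ from $t$ and passing to a subsequence, we may therefore assume that $v(t)\ne0$.

The Newton polygon now gives $-v(w_i)=\gamma_1p^{e_i}+\gamma_2$ on a subsequence, with fixed rational numbers $\gamma_1>0$ and $\gamma_2$. Compare this with (3.3) and apply Siegel–Mahler. ∎

For types 1 and 2 the separable degree is prime to $p$ and exceeds $1$. Lemma 4.3 thus excludes them.

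**Lemma 4.4.** *In case (b), suppose that $f$ has separable degree $>1$ and is of type 3 with $m\ge2$. Then $g$ is covered by the same $\pi$.*

*Proof.* Let $A$ cover $f$, let $\pi(\alpha')=\alpha$, and put $z_j=(A^{m_i-j}(\alpha'))_i\in K^*$. The field $T=k(z_0,z_1,\dots)^{\rm perf}$ is an infinite Galois extension of $C_f=k(z_0)^{\rm perf}$, unramified at finite places. If $g$ has separable degree $>1$, define $C_g$ similarly.

Let $L=k\Phi(E_0)$ be the curve field generated by $s$, $C_f$ and, when it is defined, $C_g$. Write $TL=k\Phi(E_\infty)$. Both fields are $\Delta$-stable.

The place of $T$ at which all $z_j$ vanish is fixed by $\Delta$. It has finitely many extensions to $TL$. Choose one of them, $\tilde{\mathfrak p}$, and let $\mathfrak p$ be its restriction to $L$. An open subgroup of $\Delta$ fixes $\tilde{\mathfrak p}$.

We claim that $\mathfrak p$ is not defined over $\mathbb F$. Otherwise $\tilde{\mathfrak p}$ is nontrivial on $\Phi(E_\infty)$, and is determined by its restriction to that field. This restriction is fixed by an open subgroup of $\operatorname{Gal}(E_\infty/E_0)$. So $\tilde{\mathfrak p}$ is fixed by an open subgroup of the infinite group $\operatorname{Gal}(TL/L)$. This is impossible, since $\tilde{\mathfrak p}$ is unramified over $L$ and its residue field is $k$.

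Hence $\mathfrak p$ has an infinite $\Sigma$-orbit. It is therefore unramified over every $\Sigma$-stable curve subfield of $L$. By Lemma 4.1, $L\cap\Omega_f$ is such a subfield, and it is unramified over the finite places of $C_f$. So $\mathfrak p$ has ramification index $m$ over $X_0$.

If $g$ were purely inseparable, $X_0=k(s)^{\rm perf}$ would be $\Sigma$-stable, and this index would be $1$. So $g$ is of type 3. The same argument, applied to $L\cap\Omega_g$, shows that $C_g/X_0$ has ramification index $m$ over the point $\pi(0)$. Thus the two quotient maps have the same degree and the same finite branch point. They coincide after rescaling $z$. ∎

By Lemmas 4.2–4.4, and by symmetry, both $f$ and $g$ are conjugate to additive polynomials. In a coordinate where $f=A$ is additive, we have $g(x)=B(x-c)+c$, where $c$ is a finite fixed point of $g$. Proposition 3.4 supplies $P$. This completes the proof of the Main Theorem. ∎

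### 4.4. Verification of Example 2.2

Put $T=\tau^2$, which is central in $\mathbb F_4\{\tau\}$. Direct computation gives
$$A^2+A=B^2+B=P,\qquad P=T^3+T^2+T+1.$$
For $Q$ a power of $2$ we get $A^Q=A+P+P^2+\dots+P^{Q/2}$, and likewise for $B$. Thus $A^Q-B^Q=A-B=\tau$, which gives the intersection of orbits.

Suppose that $A^n$ commutes with $B'^n$, where $B'=cBc^{-1}$ and $c\in k^\times$. The leading coefficients show that $c\in\mathbb F$. Replacing $n$ by a multiple, we may assume that $c\in\mathbb F_{4^n}$. Then $T^n$ is central in the skew field $\mathbb F_{4^n}(\tau)$. Let $Q$ be the largest power of $2$ dividing $n$.

No nontrivial scaling of $(A,T)$ preserves the equation $A^2+A=P$. Hence $\mathbb F_2(A^n,T^n)=\mathbb F_2(A^Q,T^Q)$. The same holds for $B'$ and $T'=cTc^{-1}$. It follows that $A^Q$, $T^Q$, $B'^Q$ and $T'^Q$ all commute.

The scalar $T'^QT^{-Q}$ commutes with $A^Q$, whose coefficient of $\tau$ is nonzero. So this scalar is $1$. Then $A^Q$ and $B'^Q$ are commuting roots of $X^2+X=P^Q$, and they differ by $0$ or $1$. Comparing the coefficients of $\tau^3$ and $\tau$ gives $c^7=1$ and $c=\omega$, a contradiction.

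## 5. Commuting rational maps

Ritt [R] proved that two commuting complex rational maps either share an iterate or are both dynamically affine; see also [E, P2]. Subsection 3.5 gives the corresponding statement in characteristic $p$, where Frobenius adds one alternative.

**Theorem 5.1.** *Let $f,g\in k(x)$ commute. Then one of the following holds.*

1. *The maps $f$ and $g$ have a common iterate.*
2. *In some coordinate both are defined over a finite field $\mathbb F_q$, and $f^a=\mathrm{Fr}_q^c\circ g^b$ for some $c\in\mathbb Z$ and $a,b\ge0$ not both zero.*
3. *Both are dynamically affine, covered by the same map $\pi$.*

*Proof.* If one of the maps is purely inseparable, Lang's theorem conjugates it to some $\mathrm{Fr}_q$. The other is then defined over $\mathbb F_q$, and 2 holds.

Otherwise, $f$ and $g$ induce commuting automorphisms of the flat field $T_{f\circ g}$. Choose $\hat f$ and $\hat g$ extending them. Then $T_f$ and $T_g$ lie in $T_{f\circ g}$, so $\Omega_f=\Omega_g$. If the core is a curve field, Proposition 3.9 gives 3. If it is infinite, Proposition 3.10 gives 1 or 2. ∎
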